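\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\sy}{\mathsf y}
\newcommand{\sz}{\mathsf z}

\title{Accessibility sets near an abnormal trajectory:\\
sharp asymptotics and non-subanalyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tr\'elat computed the quadratic contact of an accessibility set with an abnormal direction, in one plane and under a pointwise constraint on the control. We describe the whole set near the end-point of the abnormal trajectory, first for a single-input affine system, then for a sub-Riemannian system of rank 2 without his additional constraint. In both cases the set is the epigraph of a Lipschitz function, whose first non-smooth terms we compute. In particular the $L^2$-sector of the sphere has a cubic contact with the abnormal direction, with an explicit coefficient, in every dimension. We also prove that the end-point of a short regular abnormal arc of an analytic structure of rank 2 is always a point where the sphere fails to be subanalytic. Hence the small spheres of an equiregular analytic structure of rank 2 are subanalytic if and only if the dimension is at most 3.
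\end{abstract}

\section{Introduction}

\subsection{Regular abnormal trajectories}
Let $X,Y$ be smooth vector fields on $\R^n$, $n\ge3$. On $[0,T]$, with $q(0)=q_0$, we consider the \emph{affine system} and the \emph{sub-Riemannian system}
\begin{align}
\dot q&=X(q)+uY(q), & |u|&\le\eta,\label{aff}\\
\dot q&=vX(q)+uY(q), & v^2+u^2&\le1.\label{sr}
\end{align}
For \eqref{aff} we set $v=1$. The reference trajectory is $\gamma(t)=e^{tX}(q_0)$.

\begin{dfn}
The trajectory $\gamma$ is \emph{regular abnormal} if some solution of $\dot p=-p\,DX(\gamma)$ satisfies, along $\gamma$ and for $t$ in a neighborhood of $[0,T]$:
\begin{itemize}
\item[$(A_1)$] $X,Y$ are independent, $\langle p,X\rangle=\langle p,Y\rangle=0$, and $a(t):=\langle p,[Y,[Y,X]]\rangle>0$.
\end{itemize}
We set $a_0=a(0)$, $a_1=a(T)$ and $a_*=\max_{[0,T]}a$.
\end{dfn}

Near $\gamma(T)$ we use \emph{adapted coordinates} $x$, that is, coordinates in which
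\[
Y=\partial/\partial x_{n-1},\qquad \gamma(T+t)=te_1,\qquad p(T+t)=dx_n .
\]
One may take $x\mapsto e^{x_{n-1}Y}e^{x_1X}\iota(x_2,\dots,x_{n-2},x_n)$ for a suitable affine map $\iota$. We write $\zeta=(x_1,\dots,x_{n-2})$ and $x'=(\zeta,x_{n-1})$.

Set $s=\int_0^tv$, $y=\int_0^tu$ and $\bar q=e^{-yY}(q)$. This is the Goh transformation. It turns both systems into
\begin{equation}\label{goh}
d\bar q=f(y,\bar q)\,ds,\qquad f(y,\cdot)=(e^{-yY})_*X .
\end{equation}
A trajectory is thus the lift of a plane curve $(s,y)$ issued from the origin, and its sub-Riemannian length is the Euclidean length of that curve.

For $y\in L^\infty(0,T)$ small and $s=t$, let $\bar E(y)=\bar q(T)$. Differentiating $\langle p,Y\rangle=0$ gives $\langle p,[Y,X]\rangle=0$, so that $d\bar E_n(0)=0$. Put
\[
L=d\bar E_\zeta(0),\qquad \cQ(y)=d^2\bar E_n(0)(y,y)=\int_0^Tay^2\,dt+O(\|y\|_1^2).
\]
Both extend continuously to $L^2(0,T)$. We shall use the following assumptions.
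\begin{itemize}
\item[$(A_2)$] $L$ is onto.
\item[$(A_3)$] $\cQ(y)\ge c\|y\|_2^2$ whenever $Ly=0$, for some $c>0$.
\item[$(A_4)$] $\cQ(y)\ge c\|y\|_2^2$ whenever $Ly\in\R e_1$, for some $c>0$.
\end{itemize}

\begin{rem}\label{remhyp}
Assumption $(A_2)$ says that $\gamma$ is strictly abnormal and of corank 1. Clearly $(A_4)$ implies $(A_3)$. Moreover $(A_4)$ holds for $T$ small, because $\|y\|_1^2\le T\|y\|_2^2$. The assumptions $(H_0)$--$(H_4)$ of \cite{T1}, made on a neighborhood of $[0,T]$, imply $(A_1)$ and $(A_2)$. Under them, $(A_3)$ and $(A_4)$ mean $T<t_c$ and $T<t_{cc}$, where $t_c$ and $t_{cc}$ are the two conjugate times of \cite{BK,T1}.
\end{rem}

\subsection{Accessibility sets}
Throughout, $\rho>0$ is fixed and small enough. For a trajectory we set $S=s(T)$ and $\delta=T-S\ge0$.

\begin{dfn}
$\Acc^\eta(T)$ is the set of end-points of the trajectories of \eqref{aff} with $\|y\|_\infty\le\rho$. $\Acc_{SR}(T)$ is the set of end-points of the trajectories of \eqref{sr} with $\delta\le\rho$.
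\end{dfn}

Both sets are compact. For \eqref{sr} we have
\begin{equation}\label{L2}
\|u\|_2^2+\|1-v\|_2^2\le2\delta .
\end{equation}
So $\rho$ only confines the trajectories to a $C^0$-neighborhood of $\gamma$. They may still turn back or make loops. If $\gamma$ is the only minimizer between its end-points, then $\Acc_{SR}(T)$ coincides near $\gamma(T)$ with the sub-Riemannian ball (Section \ref{sectors}).

\subsection{Known results and aim of the article}
Building on Bonnard and Kupka \cite{BK}, Tr\'elat \cite{T1} proved that for $T<t_c$ the trace of $\Acc^\eta(T)$ on the plane $(x_1,x_n)$ is bounded by a curve $x_n=A_Tx_1^2+o(x_1^2)$. For \eqref{sr} and $T<t_{cc}$ he obtained the same branch for $x_1\ge0$, for controls which are $L^\infty$-close to $(1,0)$. He also showed that the sphere has a second part, the \emph{$L^2$-sector}, whose contact with $\gamma$ he left undetermined. Finer expansions are known for a three-parameter family of Martinet metrics on $\R^3$, see \cite{ABCK,BT}. In general, tangent hyperplanes to spheres are studied in \cite{T3,Ag}, and a normal form of the end-point mapping is given in \cite{AB}. Rizzi and Rovelli \cite{RR} prove that small spheres are Lipschitz hypersurfaces, under an index condition which excludes regular abnormal minimizers in the nilpotent approximation.

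Our aim is to describe the accessibility sets in all directions and beyond order 2, for all $T<t_c$ in the affine case (Theorem \ref{thaff}) and all $T<t_{cc}$ in the sub-Riemannian case (Theorem \ref{thsr}). These ranges cannot be extended past the conjugate times, since $\gamma(T)$ then becomes an interior point \cite{T1}. The contact of both sectors follows (Corollary \ref{corsect}). In Section \ref{secsub} we drop $(A_2)$ and prove that analytic spheres are not subanalytic at $\gamma(T)$.

Below, $c$ and $C$ denote positive constants which may change from line to line.

\section{Asymptotics of the accessibility sets}
We first write the last coordinate of an end-point as a smooth function plus the integral of a square. The non-smooth terms then come from short arcs on which this square cannot vanish.

\subsection{Single-input affine systems}
Assume $(A_1)$ and $(A_3)$. For $\Xi=(\bar q,\bar p)$ let $h_y(\Xi)=\langle\bar p,f(y,\bar q)\rangle$. Along $\Xi_0=(\gamma,p)$ and at $y=0$ we have $\partial_yh_y=0$ and $\partial^2_yh_y=a$. Hence, nearby,
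\begin{equation}\label{square}
h_y(\Xi)=H(\Xi)+\tfrac12\alpha(\Xi,y)\,(y-\sy(\Xi))^2,
\end{equation}
where $H,\sy,\alpha$ are smooth, $\sy(\Xi_0)=0$ and $\alpha(\Xi_0,0)=a$. Since $L$ has finite rank, we can fix $K$ so large that $\cQ(y)+K|Ly|^2$ is coercive on $L^2$. Let $\mathcal A$ be the operator of this form. For $\pi=(\nu,S)\in\R^{n-2}\times\R$ near $(0,T)$, set
\[
\varphi_\nu(x)=x_n+\tfrac K2|\zeta-\nu|^2 .
\]
The next lemma applies the classical method of fields of extremals (see \cite{ASa}) to \eqref{goh}. It allows $s$ to be non-monotone.

\begin{lem}\label{field}
There are functions $\cV(\pi)$ and $g_\pi(s,\bar q)$, smooth in all variables for $s$ near $[0,T]$ and $\bar q$ near $\gamma(s)$, with the following property. Let $(s,y)$ be a Lipschitz plane curve from $s=0$ to $s=S$, with $y$ small, whose lift $\bar q$ from $q_0$ stays in this domain. Then its end-point $x$ satisfies
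\begin{equation}\label{id0}
\varphi_\nu(x)=\cV(\pi)+I,\qquad I=\frac12\int\alpha z^2\,ds,\qquad z=y-g_\pi(s,\bar q),
\end{equation}
where $\alpha>0$ is a smooth function of $(\pi,s,\bar q,y)$. If $\nu=(S-T)e_1$, then $\cV(\pi)=0$, and $g_\pi=0$, $\alpha=a(s)$ at $\bar q=\gamma(s)$, $y=0$.
\end{lem}

\begin{proof}
Consider the trajectories of $\vec H$ with $\Xi(S)=(x,d\varphi_\nu(x))$. If $\nu=(S-T)e_1$, one of them is $\Xi_0$. We claim that for $\pi=(0,T)$ and $s_0\in[0,T]$ the map $x\mapsto\bar q(s_0)$ is regular at $0$.

Let $\delta\Xi$ be a linearized trajectory of this family with $\delta\bar q(s_0)=0$. Let $\delta y$ equal $d\sy(\delta\Xi)$ on $[s_0,T]$ and $0$ before. Integrating the derivative of $\langle\delta\bar p,\delta\bar q\rangle$ gives Jacobi's identity
\[
\cQ(\delta y)+K|L\delta y|^2=\langle\delta\bar p,\delta\bar q\rangle(s_0)=0 .
\]
So $\delta y=0$, hence $\delta\bar q(T)=0$. This proves the claim.

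The method of characteristics now gives a solution of $\partial_sV+H(\bar q,\partial_{\bar q}V)=0$, $V(S,\cdot)=\varphi_\nu$, on a fixed neighborhood of the graph of $\gamma$, depending smoothly on $\pi$. Set $g_\pi=\sy(\bar q,\partial_{\bar q}V)$ and $\cV(\pi)=V(0,q_0)$. By \eqref{square}, $dV=\frac12\alpha z^2ds$ along every lift. As $\varphi_\nu$ does not depend on $x_{n-1}$, this gives \eqref{id0}.
\end{proof}

Let $\Xi_\pi=(\bar q_\pi,\bar p_\pi)$ be the characteristic with $\bar q_\pi(0)=q_0$. Let $y_\pi=\sy(\Xi_\pi)$, and let $\zeta_\pi$ be the $\zeta$-component of $\bar q_\pi(S)$. By \eqref{id0}, $y_\pi$ minimizes $\varphi_\nu$ among graphs over $[0,S]$, and the minimum is $\cV(\pi)$. Differentiating the minimum and the stationarity condition, we get
\begin{equation}\label{env}
\partial_\nu\cV=K(\nu-\zeta_\pi),\qquad \partial_\nu y_\pi|_{\pi=(0,T)}=K\mathcal A^{-1}L^* .
\end{equation}

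\begin{lem}\label{apriori}
Consider a trajectory defining a point of $\Acc^\eta(T)$ or $\Acc_{SR}(T)$. Let $\pi=(\nu,T-\delta)$ with $|\nu|+\delta=O(r)$, and $M=\|z\|_\infty$. Then $|z(0)|\le Cr$, $|\bar q-\bar q_\pi(s)|\le C\|z\|_1$, and
\begin{equation}\label{gron}
\dot z=u+v\beta,\qquad |\bar q-\gamma(s)|+|y|+|\alpha-a(t)|+|\beta|\le C(M+r).
\end{equation}
In the sub-Riemannian case, moreover,
\begin{equation}\label{coer}
M^2\le C\big(r^2+\|z\|_2^2+\sqrt\delta\,\|z\|_2\big),\qquad I\ge c\|z\|_2^2-Cr^3 .
\end{equation}
\end{lem}

\begin{proof}
We have $z(0)=-y_\pi(0)$ and $\dot{\bar q}=vf(g_\pi+z,\bar q)$. The curve $\bar q_\pi(s(t))$ solves the same equation with $z=0$. The function $\beta(s,\bar q,y)=-\partial_sg_\pi-\partial_{\bar q}g_\pi\cdot f$ vanishes at $(s,\gamma(s),0)$ when $\pi=(0,T)$. So Gronwall's lemma gives everything up to \eqref{gron}.

By \eqref{L2}, $\|\dot z\|_2\le\sqrt{2\delta}+C(M+r)$. Together with $M^2\le z(0)^2+2\|z\|_2\|\dot z\|_2$, this gives the first inequality of \eqref{coer}. Writing $v=1-(1-v)$ we get $I\ge c\|z\|_2^2-CM^2\delta$. The second inequality follows, because $\delta$ is small and $C\delta^{3/2}\|z\|_2\le\frac c4\|z\|_2^2+C'\delta^3$.
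\end{proof}

For the rest of Section 2 we assume $(A_2)$ as well. Let $J_\zeta$ minimize $\cQ$ on $\{Ly=\zeta\}$, and set
\[
Q(x')=\tfrac12\cQ(J_\zeta),\qquad \ell_0(x')=-J_\zeta(0),\qquad
\ell_1(x')=x_{n-1}-d\bar E_{n-1}(0)J_\zeta-J_\zeta(T).
\]
The linear forms $\ell_0,\ell_1$ measure the jumps along $Y$ that the optimal linearized trajectory makes at its two ends. The number $A=Q(e_1)$ is the coefficient $A_T$ of \cite{T1}.

By \eqref{env}, $\partial_\nu\zeta_\pi=KL\mathcal A^{-1}L^*$ is invertible. So, given $(x',S)$, we \emph{choose $\nu$ such that $\zeta_\pi=\zeta$}, and we define the smooth functions
\[
\Phi(\zeta,S)=\bar q_{\pi,n}(S),\qquad m_0=-y_\pi(0),\qquad m_1=x_{n-1}-\bar q_{\pi,n-1}(S)-y_\pi(S).
\]
For $S=T$, \eqref{env} shows that the linear part of $\zeta\mapsto y_\pi$ is $J_\zeta$. In particular $J_\zeta$ is a smooth function of time. The functions $\Phi$, $\partial_\zeta\Phi=K(\nu-\zeta)$, $m_0$ and $m_1$ vanish when $x'=(S-T)e_1$. Hence, for $S=T-\delta$ and $r=|x'|+|\delta|$,
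\begin{equation}\label{taylor}
\Phi(\zeta,S)=Q(x'+\delta e_1)+O(r^3),\qquad m_i=\ell_i(x'+\delta e_1)+O(r^2).
\end{equation}
For a trajectory ending at $x$ we obtain
\begin{equation}\label{id}
x_n=\Phi(\zeta,S)+I,\qquad z(0)=m_0,\qquad z(T)=m_1+O(|I|).
\end{equation}
The first equality is \eqref{id0}. For the last one, note that $f(y,\bar q)=X(\bar q+ye_{n-1})$ in adapted coordinates. Therefore $z(T)=-\sy(x,d\varphi_\nu(x))$, and $m_1$ is the same expression at the point $(x',\Phi)$.

Upper bounds will come from the following construction.

\begin{lem}\label{real}
Let $r=|x'|+\delta$ be small. Let $(s,\sz)$ be a Lipschitz plane curve from $(0,m_0)$ to $(S,m_1)$, of length at most $2T$, along which $s$ stays within $O(r)$ of $[0,T]$ and $\sz$ has total variation $O(r)$. Put $\Lambda=\int|\sz||ds|$. Then there is a smooth function $w$, with $\|w\|_{C^1}=O(r)$, such that the curve $(s,\sz+w(s))$ starts at the origin and its lift ends at $(x',x_n)$, where
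\[
x_n=\Phi(\zeta,S)+\frac12\int a(s)\sz^2ds+O\Big(r\int\sz^2|ds|+\Lambda^2\Big).
\]
Its length exceeds that of $(s,\sz)$ by at most $Cr^2$.
\end{lem}

\begin{proof}
By $(A_2)$ and density, there is an $(n-1)$-dimensional space of smooth functions $\psi$ with $\psi(0)=0$ on which $\psi\mapsto(L\psi,\,d\bar E_{n-1}(0)\psi+\psi(T))$ is invertible. Take $w=y_\pi+\psi$. For $\psi=0$, Gronwall's lemma gives $\bar q=\bar q_\pi(s)+O(\Lambda)$, so the first $n-1$ coordinates of the end-point are $x'+O(\Lambda)$. Their derivative in $\psi$ is within $O(r+\|\psi\|)$ of the invertible map above. Thus some $\psi=O(\Lambda)$ gives exactly $x'$. Then $z=\sz+O(\Lambda)$ and $\alpha=a(s)+O(r)$, and \eqref{id} gives $x_n$. Finally, if $(s,\sz)$ has unit speed, the new speed is at most $1+|w'\dot\sz|+w'^2/2$.
\end{proof}

Let $\Psi_\eta(x')=\min\{x_n:(x',x_n)\in\Acc^\eta(T)\}$. Our result for affine systems is as follows.

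\begin{thm}\label{thaff}
Assume $(A_1)$--$(A_3)$, and let $0<\eta\le\eta_0$.
\begin{enumerate}
\item For $|x'|\le c\eta$, with constants independent of $\eta$,
\[
\Psi_\eta(x')=\Phi(\zeta,T)+\frac{a_0|\ell_0(x')|^3+a_1|\ell_1(x')|^3}{6\eta}+O\Big(\frac{|x'|^4}{\eta^2}\Big).
\]
Here $\Phi(\zeta,T)=Q(x')+O(|x'|^3)$ is smooth and does not depend on $\eta$.
\item Near $\gamma(T)$ we have $\Acc^\eta(T)=\{x_n\ge\Psi_\eta(x')\}$, and $\Psi_\eta$ is Lipschitz.
\end{enumerate}
\end{thm}

\begin{rem}
Since $\ell_1(e_{n-1})=1$, the boundary is never of class $C^3$. On the $x_1$-axis we recover $x_n\sim Ax_1^2$ for $x_1=o(\eta)$. The independence of $\eta$ stated in \cite{T1} holds only for this first term, unless $\ell_0(e_1)=\ell_1(e_1)=0$. For instance, for $\dot q=(1+q_2,\,u,\,q_2^2/2)$ and $q_0=0$, the boundary in the plane $(x_1,x_3)$ is $x_3=x_1^2/(2T)+|x_1|^3/(3\eta T^3)+O(x_1^4)$.
\end{rem}

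\begin{proof}[Proof of Theorem \ref{thaff}]
1. Let $r=|x'|$. We apply Lemma \ref{real} to the function $\sz$ which goes from $m_0$ to $0$ with slope $\pm(\eta-C_1r)$, stays at $0$, and goes to $m_1$ with a slope of the same size. If $C_1$ is large and $r/\eta$ is small, then $|\sz'+w'|\le\eta$. Moreover $\Lambda=O(r^2/\eta)$. This gives the upper bound.

Now take a trajectory ending at $(x',\Psi_\eta(x'))$. By \eqref{id} and the upper bound, $\|z\|_2^2\le CI\le Cr^3/\eta$. If $M\ge r$, then $z$ is $C(\eta+M)$-Lipschitz, so that $\|z\|_2^2\ge cM^3/(\eta+M)$. In all cases, therefore, $M\le Cr$. Thus $|\dot z|\le\eta+Cr$, $\alpha=a(t)+O(r)$, and the end values of $z$ are $\ell_i(x')+O(r^2)$. Integrating the square of $|z(t)|\ge(|z(0)|-(\eta+Cr)t)_+$, and of the similar inequality at $T$, gives the lower bound.

2. Let $E=(E',E_n)$ be the end-point mapping. It is smooth for the norm $\|y\|_\infty$, and $E'$ is a submersion at $0$. Fix $\sigma$ small compared with $\eta$ and $\rho$. Choose $u_1$ with $E'(u_1)=0$ and $0<\|u_1\|_\infty\le\sigma$. By \eqref{id}, $E_n(u_1)>0$.

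Let $u$ be admissible and $x=E(u)$. If $x\to0$, then $\|z\|_2\to0$ by \eqref{id}. Since $z$ is uniformly Lipschitz, $M$ and $\|y\|_\infty$ tend to $0$ as well. So we may assume $\|y\|_\infty\le\sigma$.

For $\theta\in[0,1]$, the control $u_\theta=(1-\theta)u+\theta u_1$ satisfies
\[
|u_\theta|\le\eta-\theta\eta/2,\qquad E'(u_\theta)=(1-\theta)x'+O(\theta\sigma^2).
\]
Given $\tilde x'$ near $0$, we add a correction $\dot\psi$ as in Lemma \ref{real}, continuous in $\theta$, so that $E'=\tilde x'$. Its size is $O(|\tilde x'-x'|+\theta|x'|+\theta\sigma^2)$. The corrected control is thus admissible for $C|\tilde x'-x'|\le\theta\le1$. By the intermediate value theorem, $(\tilde x',\tilde x_n)\in\Acc^\eta(T)$ whenever $x_n+C|\tilde x'-x'|\le\tilde x_n\le E_n(u_1)/2$. Both assertions follow.
\end{proof}

\subsection{The sub-Riemannian case}
\subsubsection{Asymptotics of the ball}
Now $ds$ can change sign, and $I$ can be negative. We call \emph{excess} of a plane curve $(s,z)$ its length minus $\int ds$. For $d>0$ let
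\[
F(m,d)=\frac{m^4}{16d}-\frac{m^2d}{8}-\frac{d^3}{48}.
\]
Set $F(0,0)=0$, and $F(m,0)=+\infty$ for $m\neq0$. Then $F$ is lower semicontinuous and decreasing in $d$.

\begin{lem}\label{loop}
A Lipschitz curve of excess $d$ whose ends have heights $z_0$ and $z_1$, in either order, satisfies
\[
\frac12\int z^2ds\ \ge\ F(z_1,d+|z_0|)\ \ge\ -\frac1{48}\big(d+|z_0|+2|z_1|\big)^3 .
\]
For all $m\in\R$ and $d>0$ there is an infinite arc of excess $d$, going from height $0$ at $s=-\infty$ to height $m$, with $\frac12\int z^2ds=F(m,d)$.
\end{lem}

\begin{proof}
With $\lambda=(z^2+d^2)/(4d)$, one checks that $\partial_dF(z,d)=-\lambda^2$ and $(\partial_zF)^2+(\frac12z^2-\lambda^2)^2=\lambda^4$. Along a unit speed curve, let $d(t)>0$ satisfy $\dot d=1-\dot s$. By the Cauchy--Schwarz inequality,
\[
\tfrac12z^2\dot s-\tfrac{d}{dt}F(z,d)=\lambda^2+(\tfrac12z^2-\lambda^2)\dot s-\partial_zF\,\dot z\ge0 .
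\]
Take $d(0)=|z_0|$, or let $d(0)\downarrow0$ if $z_0=0$. Since $F(z_0,|z_0|)\le0$, the first inequality follows. The symmetry $(t,s)\mapsto(-t,-s)$ exchanges the two ends. The second inequality is immediate.

Equality is attained on Euler's non-periodic elastica
\[
s=t-2\lambda\tanh(t/\lambda),\qquad z=\pm2\lambda/\cosh(t/\lambda),\qquad t\le t_0\le+\infty .
\]
Indeed, with $\theta=\tanh(t_0/\lambda)$, its excess is $d=2\lambda(1+\theta)$ and its final height satisfies $m^2=4\lambda^2(1-\theta^2)$. Moreover $\frac12\int z^2ds=2\lambda^3\int_{-1}^\theta(2\tau^2-1)\,d\tau=F(m,d)$. Every pair $(m,d)$ arises in this way.
\end{proof}

An excess $d$ can be shared between the two ends of $\gamma$ and a loop placed where $a$ is largest. This leads to the function
\[
\Gamma(d,m_0,m_1)=\min_{d_i\ge0,\ d_0+d_1+d_2=d}\Big(a_0F(m_0,d_0)+a_1F(m_1,d_1)-\frac{a_*}{48}d_2^3\Big),\qquad d>0 .
\]
It is homogeneous of degree 3, non-increasing in $d$, and lower semicontinuous. It is also the infimum over positive $d_i$, so it is continuous.

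Assume $(A_4)$, so that $A>0$. Write $Q=A\xi^2+Q_0$, where $\xi$ is the linear form $\partial_1Q/(2A)$. Then $Q(x'+\delta e_1)=A(\xi+\delta)^2+Q_0(x')$. Set
\[
N=\sqrt{a_0}\,\ell_0^2+\sqrt{a_1}\,\ell_1^2,\qquad \hat x=x'+\xi_-e_1,\qquad \Phi_0(\zeta)=\min_{S\text{ near }T}\Phi(\zeta,S),
\]
where $\xi_\pm=\max(\pm\xi,0)$. The function $\Phi_0$ is smooth, since $\partial_S^2\Phi(0,T)=2A$. Finally let $\Psi(x')=\min\{x_n:(x',x_n)\in\Acc_{SR}(T)\}$.

\begin{thm}\label{thsr}
Assume $(A_1)$, $(A_2)$ and $(A_4)$.
\begin{enumerate}
\item Near $\gamma(T)$ we have $\Acc_{SR}(T)=\{x_n\ge\Psi(x')\}$. The function $\Psi$ is Lipschitz and semiconcave.
\item As $x'\to0$,
\[
\Psi(x')=Q_0(x')+\max_{\sigma\ge0}\Big(\xi\sigma^2+\frac12N(\hat x)\,\sigma-\frac{\sigma^4}{4A}\Big)+O(|x'|^3).
\]
\item As $x'\to0$ in a cone $\xi\le-\theta|x'|$, where $\theta>0$,
\[
\Psi(x')=\Phi_0(\zeta)+\Gamma\big(-\xi,\ell_0(\hat x),\ell_1(\hat x)\big)+o(|x'|^3).
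\]
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: proof of 1.} By \eqref{coer}, \eqref{taylor} and \eqref{id}, and since $\rho$ is small, every trajectory ending near $0$ satisfies
\begin{equation}\label{rigid}
x_n\ge c\delta^2-C|x'|^2 .
\end{equation}
By \eqref{L2}, its control tends to $(1,0)$ in $L^2$ as $x\to0$. After reparametrization, the constraint in \eqref{sr} can be replaced by $e:=\int_0^T(v^2+u^2)\le T$.

As in \cite[Lemma 3]{Ag}, we straighten the end-point mapping. By $(A_2)$, the map $(v,u)\mapsto(x',e)$ is a submersion of $L^2$ at $(1,0)$. So it is part of a chart $(x',e,h)$ whose image is a product of small balls. In this chart $x_n$ is a smooth function, with bounded first and second derivatives. Hence $\Psi=\inf_{e\le T,\,h}x_n(\cdot,e,h)$ is Lipschitz and semiconcave. For fixed $x'$, the values of $x_n$ on the connected set $\{e<T\}$ form an interval with infimum $\Psi(x')$. If $e<T$ then $\delta>0$, so $x_n(0,e,0)>0$ by \eqref{rigid}. For small $x'$, the interval therefore reaches a fixed positive height. This proves 1. It also shows that the points above the graph are reached with length less than $T$.

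\medskip
\emph{Step 2: upper bound in 2.} From now on $r=|x'|$. Let $0\le\delta\le Cr$, $0<\sigma\le1$, and $N_\delta=\sqrt{a_0}m_0^2+\sqrt{a_1}m_1^2$. Let $\chi$ be a cut-off function, equal to $1$ near $0$ and to $0$ beyond $T/3$. The function
\[
\sz(s)=m_0\chi(s)e^{-\sqrt{a_0}s/\sigma}+m_1\chi(S-s)e^{-\sqrt{a_1}(S-s)/\sigma}
\]
satisfies $\frac12\int\sz'^2=N_\delta/(4\sigma)+O(r^2)$ and $\Lambda=O(\sigma r)$. By Lemma \ref{real}, there is $C_1$ such that
\begin{equation}\label{upper}
\delta\ge\frac{N_\delta}{4\sigma}+C_1r^2\ \Longrightarrow\
\Psi(x')\le\Phi(\zeta,T-\delta)+\frac{\sigma N_\delta}4+C(\sigma^2r^2+\sigma r^3).
\end{equation}
Let $\delta_\sigma=\sigma^2/(2A)-\xi$. For all $\delta$ and $\sigma$ we have
\begin{equation}\label{alg}
A(\xi+\delta)^2-\sigma^2\delta=\xi\sigma^2-\frac{\sigma^4}{4A}+A(\delta-\delta_\sigma)^2 .
\end{equation}
Take $\delta=\delta_\sigma$. The quantity $4\sigma(\delta-C_1r^2)-N_\delta$ is nonpositive at the least $\sigma\ge0$ for which $\delta\ge C_1r^2$, and it is positive at $\sigma=C\sqrt r$. Choose a zero $\sigma$ in between. (If $\sigma=0$ then $N_\delta=0$, and we use $\sz=0$.) Then $\sigma\delta=O(r^2)$ and $0\le\delta-\xi_-\le\delta$, so that $\sigma N_\delta=\sigma N(\hat x)+O(r^3)$. Now \eqref{taylor}, \eqref{upper} and \eqref{alg} give the upper bound. In particular
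\begin{equation}\label{crude}
\Psi\le Q_0+A\xi_+^2+Cr^{5/2}.
\end{equation}

\emph{Step 3: estimates on optimal trajectories.} Consider a trajectory ending at $(x',\Psi(x'))$. By \eqref{rigid} and \eqref{crude}, $\delta\le Cr$. Since $\Phi(\zeta,S)\ge Q_0+A\xi_+^2-Cr^3$, inequalities \eqref{coer} and \eqref{crude} give $|I|+\|z\|_2^2\le Cr^{5/2}$.

We claim that $\delta\|z\|_2^2\le Cr^4$. Let $C_2$ be large. The claim is clear if $\delta\le C_2r^2$. Otherwise \eqref{upper} applies with $\sigma=C_2r^2/\delta$ and gives $I\le Cr^4/\delta$, so the claim follows from \eqref{coer}. By \eqref{coer} again, $M\le Cr$. Also
\[
\int|z\dot z|\le\|z\|_2(\sqrt{2\delta}+Cr)\le Cr^2 .
\]
Let $\beta_0(t)=\beta(s,\bar q,g_\pi(s,\bar q))$. Then $\beta=\beta_0+O(|z|)$, and $|\beta_0|+|\dot\beta_0|\le Cr$ by \eqref{gron}. An integration by parts gives
\[
\int v\beta\dot z=\int\beta_0\dot z+O\Big(\int|z\dot z|+r\delta\Big)=O(r^2).
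\]
Since $\dot z^2\le u^2+2v\beta\dot z$, we conclude that $\frac12\int\dot z^2\le\delta+Cr^2$.

\medskip
\emph{Step 4: lower bound in 2.} Let $\sigma$ realize the maximum in the statement. Then $\sigma\le C\sqrt r$, $\delta_\sigma\ge\xi_-$ and $4\sigma\delta_\sigma=N(\hat x)$. By Step 3, $I\ge\frac12\int a(t)z^2dt-Cr^3$. As $\min z^2\le\|z\|_2^2/T$, we have
\[
\frac12\int az^2+\frac{\sigma^2}2\int\dot z^2\ge\sigma\int\sqrt a\,|z\dot z|
\ge\frac\sigma2\big(\sqrt{a_0}z(0)^2+\sqrt{a_1}z(T)^2\big)-C\sigma\|z\|_2^2 .
\]
Hence $I\ge\frac\sigma2N(x'+\delta e_1)-\sigma^2\delta-Cr^3$. Moreover
\[
\tfrac\sigma2|N(x'+\delta e_1)-N(\hat x)|\le C\sigma r\big(|\delta-\delta_\sigma|+\delta_\sigma\big)\le A(\delta-\delta_\sigma)^2+Cr^3 .
\]
The lower bound now follows from \eqref{taylor}, \eqref{id} and \eqref{alg}.

\medskip
\emph{Step 5: proof of 3.} It is enough to consider a sequence $x'\to0$ along which $r^{-1}(-\xi,\ell_0(\hat x),\ell_1(\hat x))$ tends to some $(d,\mu_0,\mu_1)$ with $d>0$, and to prove that $r^{-3}(\Psi-\Phi_0)\to\Gamma(d,\mu_0,\mu_1)$. The minimum defining $\Phi_0$ is attained at $S=T-\bar\delta$, where $\bar\delta=-\xi+O(r^2)$.

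Choose $d_0,d_1,d_2>0$ with sum less than $d$, and $s_*\in(0,T)$. Take the arcs of Lemma \ref{loop} for $(\mu_0,d_0)$, $(\mu_1,d_1)$ and $(0,d_2)$. Cut off their infinite tails, and join the cuts vertically to the axis. This changes their excesses and integrals as little as we wish. Reverse the first arc by $(t,s)\mapsto(-t,-s)$, and dilate all three by $r$. Place them at $0$, $T-\bar\delta$ and $s_*$ respectively, and join them along the axis. Vertical segments of length $o(r)$ adjust the end values to $m_0$ and $m_1$. For small $r$, Lemma \ref{real} gives a trajectory of length at most $T$. Optimizing the choices, we get $\limsup r^{-3}(\Psi-\Phi_0)\le\Gamma(d,\mu_0,\mu_1)$.

Conversely, take an optimal trajectory. We have $\Phi(\zeta,T-\delta)\ge\Phi_0+c(\delta-\bar\delta)^2$. So the bound just proved and \eqref{coer} give $(\delta-\bar\delta)^2+\|z\|_2^2\le Cr^3$. In particular $r^{-1}(\delta,z(0),z(T))\to(d,\mu_0,\mu_1)$. Since $\sqrt{v^2+\dot z^2}\le1+|u\beta|+\beta^2/2$, the curve $(s,z)$ has excess at most $\delta+o(r)$.

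Fix an integer $k\ge2$. Cut $[0,T]$ into $k$ intervals of length at most $2T/k$, at times where $z^2\le Ck\|z\|_2^2=o(r^2)$. On each interval replace $\alpha$ by a value taken there by $a$, using $a_0$ on the first interval and $a_1$ on the last. This changes $I$ by $O(r^3/k+r^4)$. Now apply Lemma \ref{loop} on each interval, with its second inequality on the inner ones. A sum of cubes of nonnegative numbers is at most the cube of their sum, so
\[
I\ge a_0F(z(0),d_0')+a_1F(z(T),d_1')-\frac{a_*}{48}d_2'^3-C\frac{r^3}k-Cr^4 ,
\]
where $d'_i\ge0$ and $\sum d_i'\le\delta+o(r)$. Since $\Psi\ge\Phi_0+I$, lower semicontinuity gives $\liminf r^{-3}(\Psi-\Phi_0)\ge\Gamma(d,\mu_0,\mu_1)-C/k$. Let $k\to\infty$.
\end{proof}

\subsubsection{The two sectors of the sphere}\label{sectors}
Let $(X,Y)$ be an orthonormal frame of a bracket-generating sub-Riemannian structure. We say that $\gamma$ is \emph{uniquely minimizing} if the closed ball $B(q_0,T)$ is compact and $\gamma$ is the only unit speed minimizer from $q_0$ to $\gamma(T)$. Short regular abnormal arcs have this property \cite{LS,AS1}.

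In that case, trajectories of \eqref{sr} whose end-points tend to $\gamma(T)$ converge uniformly to $\gamma$, by compactness. Their controls converge weakly, so $\delta\to0$. Hence $B(q_0,T)=\Acc_{SR}(T)$ near $\gamma(T)$.

\begin{cor}\label{corsect}
Under the assumptions of Theorem \ref{thsr},
\begin{align*}
\Psi(x_1e_1)&=Ax_1^2+\sqrt{A/2}\;N(e_1)\,x_1^{5/2}+O(x_1^3)&&(x_1\ge0,\ \text{$L^\infty$-sector}),\\
\Psi(x_1e_1)&=\frac{a_*}{48}\,x_1^3+o(|x_1|^3)&&(x_1\le0,\ \text{$L^2$-sector}),\\
\Psi(x_{n-1}e_{n-1})&=\tfrac38\big(Aa_1^2/2\big)^{1/3}|x_{n-1}|^{8/3}+O(|x_{n-1}|^3).
\end{align*}
If $\gamma$ is uniquely minimizing, then the sphere $S(q_0,T)$ coincides near $\gamma(T)$ with the graph of $\Psi$.
\end{cor}

\begin{proof}
The first and third lines follow from part 2, since $Q_0$ vanishes on both axes, $\xi(e_{n-1})=0$ and $N(e_{n-1})=\sqrt{a_1}$. For the second line use part 3, where now $\hat x=0$ and $\Phi_0=0$. The graph lies on the boundary of the ball, hence on the sphere. By Step 1, the points above it are at distance less than $T$.
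\end{proof}

\paragraph{Example: the Martinet case.}
Take the distribution $\ker(dq_3-\frac12q_2^2dq_1)$ and the metric $(1+c_1q_2)^2dq_1^2+(1+c_2q_1+c_3q_2)^2dq_2^2$, with $c_1\ne0$ and $1+c_2T>0$. Let $\gamma(t)=(t,0,0)$ and $x_1=q_1-T$. Then $a(t)=(1+c_2t)^{-2}$. The optimal linearized trajectory has $q_2\equiv-x_1/(c_1T)$. So $A=1/(2Tc_1^2)$ and $N(e_1)=(2+c_2T)/(c_1T)^2$. The two branches in the plane $q_2=0$ are
\[
q_3=\frac{x_1^2}{2Tc_1^2}+\frac{2+c_2T}{2|c_1|^3T^{5/2}}\,x_1^{5/2}+O(x_1^3),\qquad
q_3\sim\frac{\max(1,(1+c_2T)^{-2})}{48}\,x_1^3 .
\]
This family is studied in \cite{BT} through its geodesics. The coefficient $1/6$ quoted in \cite{T1} for the second branch corresponds to the rescaled variables $x_1/(2T)$ and $q_3/T^3$.

\section{Application: non-subanalyticity of the spheres}\label{secsub}
Small spheres of analytic structures of step 2 are subanalytic \cite{AS2}. On the other hand, subanalyticity fails in the flat Martinet case \cite{ABCK}, for the Martinet metrics above \cite{T2}, and in the Engel group \cite{SP}. These results rely on the particular form of the geodesic equations. We show that the failure is general. Assumption $(A_2)$ is not needed here, so $\gamma$ may have any corank and may also be normal.

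\subsection{Statement}
\begin{thm}\label{thsub}
Let $X,Y$ and the adapted coordinates be real-analytic, and assume $(A_1)$ and $(A_4)$. Then $\Acc_{SR}(T)$ is not subanalytic in any neighborhood of $\gamma(T)$. If $\gamma$ is uniquely minimizing, the same holds for the ball $B(q_0,T)$ and for the sphere $S(q_0,T)$.
\end{thm}

For a distribution $\Delta$, let $\Delta^2=\Delta+[\Delta,\Delta]$ and $\Delta^3=\Delta^2+[\Delta,\Delta^2]$.

\begin{cor}\label{corsub}
Let $\Delta$ be an analytic bracket-generating distribution of rank 2, with any analytic metric. If $\Delta^3(q_0)\ne\Delta^2(q_0)$, then no sphere $S(q_0,T)$ of small radius is subanalytic. In particular, if $\Delta$ is equiregular, the small spheres are subanalytic if and only if the dimension is at most 3.
\end{cor}

\begin{proof}
Take a covector at $q_0$ which annihilates $\Delta^2$ but not $\Delta^3$. It lies on a regular abnormal extremal \cite{LS}, which is an integral curve of an analytic vector field. Choose an analytic orthonormal frame such that its projection is an integral curve of $X$. Then $(A_1)$ holds, up to the sign of $p$. For small $T$, $(A_4)$ holds by Remark \ref{remhyp} and $\gamma$ is uniquely minimizing. So Theorem \ref{thsub} applies. An equiregular $\Delta$ satisfies $\Delta^3\neq\Delta^2$ in dimension at least 4. Otherwise its step is at most 2, and \cite{AS2} applies.
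\end{proof}

\subsection{Proof of Theorem \ref{thsub}}
We follow a one-parameter family of minimizers tending to $\gamma$. As in the Martinet case \cite{BT}, they solve a singularly perturbed equation with a small parameter $\e$. We continue them to complex $\e$. There the exponentially small interaction between the two ends of $\gamma$ becomes an oscillation of leading order, which no convergent Puiseux series can have. The reduction used below is the Liouville--Green transformation of singular perturbation theory \cite{W}.

By $(A_4)$, we can take $K$ so large that $\cQ(y)+K|Ly-\theta e_1|^2$ is coercive in $(y,\theta)\in L^2\times\R$. Then
\[
k:=\min_y\big(\cQ(y)+K|Ly-e_1|^2\big)>0 .
\]
Let $\pi=(\tau e_1,T-\delta)$, with $\tau,\delta\ge0$, and let $r=\tau+\delta$. Recall that $\Xi_\pi=\Xi_0$ when $\nu=(S-T)e_1$. With \eqref{env}, this gives constants $l_0,l_1$ such that
\begin{equation}\label{lin}
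\begin{aligned}
\cV(\pi)&=\tfrac k2r^2+O(r^3), & K(\tau-\zeta_{\pi,1})&=kr+O(r^2),\\
-y_\pi(0)&=l_0r+O(r^2), & -\bar q_{\pi,n-1}(S)-y_\pi(S)&=l_1r+O(r^2).
\end{aligned}
\end{equation}
Fix a real number $\kappa\neq-l_1$. For small $\tau>0$ we minimize on $\Acc_{SR}(T)$ the polynomial
\[
G_\tau(x)=\varphi_{\tau e_1}(x)+\tfrac K2(x_{n-1}-\kappa\tau)^2 .
\]
At a minimum point $x$, we define $\e\ge0$ by
\begin{equation}\label{defeps}
\e^4=\langle dG_\tau(x),X(x)\rangle^2+\langle dG_\tau(x),Y(x)\rangle^2 .
\end{equation}

\begin{lem}\label{bounds}
As $\tau\to0$ we have $x=O(\tau)$ and $\e^2\sim k\tau$. A trajectory ending at $x$ is the lift of a graph $y(s)$, $0\le s\le S$. It has a covector lift $\Xi=(\bar q,\bar p)$ such that, with $'=d/ds$,
\begin{gather}
\Xi'=\vec h_y(\Xi),\qquad y'=\frac u{\sqrt{1-u^2}},\qquad \e^2u'=\partial_yh_y(\Xi),\label{ode}\\
\bar q(0)=q_0,\qquad y(0)=0,\qquad \bar p(S)=dG_\tau(x),\label{bc1}\\
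\bar p_{n-1}(S)=-\e^2u(S),\quad \langle\bar p(S),X(x)\rangle=-\e^2\sqrt{1-u(S)^2},\quad \int_0^S\!\frac{ds}{\sqrt{1-u^2}}=T,\label{bc2}
\end{gather}
where $x=\bar q(S)+y(S)e_{n-1}$. Moreover $\delta$, $y$ and $\Xi-\Xi_0(s)$ are $O(\e^2)$, and $u=O(\e)$.
\end{lem}

\begin{proof}
We first build a competitor. Take $S=T-C_1\tau^{3/2}$ and the graph of $y_\pi+\sz$. Here $\sz$ is linear on two end intervals of length $\sqrt\tau$ and zero between them. Its end values, which are $O(\tau)$, are chosen so that $y(0)=0$ and $y(S)=\kappa\tau-\bar q_{\pi,n-1}(S)$. For $C_1$ large the length is at most $T$. By Gronwall's lemma, $\bar q=\bar q_\pi+O(\tau^{3/2})$. So \eqref{id0} gives $\min G_\tau\le\frac k2\tau^2+C\tau^{5/2}$.

For an optimal trajectory, \eqref{id0}, \eqref{coer} and \eqref{lin} give
\[
\min G_\tau\ge\tfrac k2(\tau+\delta)^2+c\|z\|_2^2+\tfrac K2(x_{n-1}-\kappa\tau)^2-C(\tau+\delta)^3 .
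\]
Since $\rho$ is small, we first get $\delta=O(\tau)$. We then get
\[
\tau\delta+\|z\|_2^2+(x_{n-1}-\kappa\tau)^2=O(\tau^{5/2}).
\]
By Lemma \ref{apriori}, the quantities $M$, $y$, $\bar q-\gamma(s)$ and $x$ are $O(\tau)$, and $\zeta=\zeta_\pi+O(\tau^{5/4})$. As $p=dx_n$ solves the adjoint equation, $X_n(x)=O(|x|^2)$. Therefore $\langle dG_\tau,X\rangle=-k\tau+o(\tau)$ and $\langle dG_\tau,Y\rangle=o(\tau)$ at $x$. Thus $\e^2\sim k\tau$.

The constraint $\delta\le\rho$ is inactive and the end-point is free. So the Maximum Principle gives an adjoint vector $\lambda$ with $\lambda(T)=dG_\tau(x)$. The minimized Hamiltonian is constant, equal to $-\e^2$, and
\[
\e^2(v,u)=-(\langle\lambda,X\rangle,\langle\lambda,Y\rangle).
\]
Let $\Xi$ be the image of $(q,\lambda)$ under the cotangent lift of $e^{-yY}$. Then $\dot\Xi=v\vec h_y(\Xi)$ and $\e^2\dot u=v\,\partial_yh_y(\Xi)$. Gronwall's lemma, applied from the final time, gives $\Xi-\Xi_0(s)=O(\e^2)$. Hence $\dot u=O(1)$, and
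\[
\|u\|_\infty\le2\|y\|_\infty/\e+\e\|\dot u\|_\infty=O(\e).
\]
Since $v$ is continuous and $S>0$, we have $v=\sqrt{1-u^2}$. Equations \eqref{ode}--\eqref{bc2} follow.
\end{proof}

Let $\vartheta(t)=\int_0^t\sqrt a$ and $\Theta=\vartheta(T)$.

\begin{lem}\label{complex}
For $C_0$ large and $\e_0$ small, there is a holomorphic function $\hat\tau$ on the convex domain
\[
\Omega=\{\e\in\mathbb C:\ |\e|<\e_0,\ \operatorname{Re}(1/\e)>C_0\}
\]
such that $\tau=\e^2\hat\tau(\e)$ for every small $\tau>0$ and every minimum point of $G_\tau$. Moreover
\[
\hat\tau(\e)=\frac1k-D_0(e^{-\Theta/\e})+O(\e)\quad\text{on }\Omega,
\]
where $D_0$ is holomorphic on the disc of radius $e^{-C_0\Theta}$ and not identically zero.
\end{lem}

\begin{proof}
We regard \eqref{ode}--\eqref{bc2} as a boundary value problem with a complex parameter $\e$. The numbers $\tau=\e^2\hat\tau$ and $S=T-\e^2D$ are among the unknowns. All remainders below are holomorphic, and uniform when the rescaled unknowns are bounded.

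\emph{Reduction of the equations.} Let $b=d\sy(\vec H)$, which vanishes along $\Xi_0$. By \eqref{square}, and because $d\sy(\vec\sy)=0$,
\[
\Xi'=\vec H-\alpha\,(y-\sy)\,\vec\sy+O((y-\sy)^2),\qquad \sy(\Xi)'=b(\Xi)+O((y-\sy)^2).
\]
Substitute $\Xi=\Xi_0(s)+\e^2P^0$, $y=\sy(\Xi)+\e^2Z$ and $u=b(\Xi)+\e W$. Note that $b(\Xi)'=O(\e^2)$. Let $\mathcal L$ be the linearization of $\vec H$ along $\Xi_0$. Then \eqref{ode} becomes
\[
(P^0)'=\mathcal LP^0-aZ\,\vec\sy(\Xi_0)+O(\e^2),\qquad Z'=\frac W\e+O(\e),\qquad W'=\frac{aZ}\e+O(\e).
\]
Set
\[
P=P^0+\e W\vec\sy(\Xi_0),\qquad U^0_\pm=a^{1/4}Z\pm a^{-1/4}W,\qquad U_\pm=U^0_\pm\pm\frac{\e a'}{8a^{3/2}}U^0_\mp .
\]
Finally write $s=(1-\e^2D/T)\,t$ with $t\in[0,T]$. This affects only the remainders, and we obtain
\begin{equation}\label{diag}
\dot P=\mathcal L(t)P+O(\e),\qquad \dot U_\pm=\pm\frac{\sqrt{a(t)}}\e U_\pm+O(\e).
\end{equation}

\emph{Solution of \eqref{diag}.} Prescribe $P(0)$, $U_-(0)=c_-$ and $U_+(T)=c_+$, and let $\mathbf c=(P(0),c_+,c_-,\hat\tau,D)$ vary in a fixed large ball of $\mathbb C^{2n+4}$. Integrate the equations for $P$ and $U_-$ from $0$, and the equation for $U_+$ from $T$. If $\operatorname{Re}(1/\e)>0$, the exponential kernels have modulus at most $1$. By the Cauchy estimates, the remainders are $O(\e)$-Lipschitz. So the contraction principle gives a unique solution in a fixed large ball of $C^0([0,T])$. It is holomorphic in $(\mathbf c,\e)$. Up to $O(\e)$, $P$ is a solution of $\dot P=\mathcal LP$, and
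\[
U_-=c_-e^{-\vartheta/\e},\qquad U_+=c_+e^{-(\Theta-\vartheta)/\e}.
\]
Put $\omega=e^{-\Theta/\e}$. Since $\int_0^T\sqrt a\,e^{-2\vartheta/\e}dt=\frac\e2(1-\omega^2)$, and likewise for $U_+$, only the cross term survives in
\[
\frac12\int_0^TW^2=\frac18\int_0^T\sqrt a\,(U_+-U_-)^2+O(\e)=-\frac\Theta4c_+c_-\omega+O(\e).
\]

\emph{The boundary conditions.} After division by $\e^2$, the $2n+4$ conditions \eqref{bc1}--\eqref{bc2} read $\mathcal F(\mathbf c,\omega)+O(\e)=0$, where $\mathcal F$ is polynomial. Among them, $2n$ conditions say that
\[
\bar q(0)=q_0,\qquad \bar p(S)=d\varphi_{\tau e_1}(\bar q(S))+O(\e^3).
\]
At leading order these are the linearized boundary conditions of the characteristic $\Xi_\pi$. By the claim in the proof of Lemma \ref{field}, they determine $P$ uniquely in terms of $(\hat\tau,D)$, namely as the first variation of $\Xi_\pi$. By \eqref{lin}, the four remaining equations of $\mathcal F=0$ are then
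\begin{equation}\label{limit}
\begin{aligned}
c_-+\omega c_+&=2a_0^{1/4}\,l_0(\hat\tau+D), & k(\hat\tau+D)&=1,\\
c_++\omega c_-&=2a_1^{1/4}\big(\kappa\hat\tau+l_1(\hat\tau+D)\big), & D&=-\tfrac\Theta4c_+c_-\omega .
\end{aligned}
\end{equation}
The left column comes from $y(0)=0$ and $x_{n-1}=\kappa\tau+O(\e^3)$. The right column comes from the last two conditions in \eqref{bc2}.

Thus $\mathcal F(\cdot,0)$ is an invertible affine map. For $|\omega|$ and $|\e|$ small, that is on $\Omega$, the contraction principle gives a unique solution $\mathbf c(\e)$ in our ball. It is holomorphic, and $\mathbf c(\e)=\mathbf c_0(\omega)+O(\e)$, where $\mathbf c_0$ is the holomorphic solution of $\mathcal F(\mathbf c_0,\omega)=0$. By Lemma \ref{bounds}, the rescaled unknowns of the minimizers are bounded. If the balls are large enough, the minimizers therefore coincide with this solution.

Let $D_0$ be the last component of $\mathbf c_0$. The formula for $\hat\tau$ follows from \eqref{limit}. Suppose that $D_0\equiv0$. Then $c_+c_-\equiv0$ as a function of $\omega$. But $c_+(0)=2a_1^{1/4}(\kappa+l_1)/k\ne0$, so $c_-\equiv0$. The first row of \eqref{limit} then makes $\omega c_+(\omega)$ constant, which contradicts $c_+(0)\neq0$.
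\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thsub}]
Suppose that $\Acc_{SR}(T)$ is subanalytic near $\gamma(T)$. The minimum points of $G_\tau$ tend to $\gamma(T)$. Bounded subanalytic sets are stable under projections and differences \cite{BM}. Hence the set
\[
\Sigma=\{(\tau,x):\ 0<\tau<\tau_0,\ x\text{ is a minimum point of }G_\tau\}
\]
is subanalytic for small $\tau_0$, and $(0,0)$ lies in its closure. By the curve selection lemma \cite{Hi}, there is an analytic arc $\theta\mapsto(\tau,x)$ through $(0,0)$ which lies in $\Sigma$ for $\theta>0$. By \eqref{defeps}, $\e^4$ is a nonzero analytic function of $\theta$ vanishing at $0$. So, along the arc, $\tau/\e^2$ is a convergent Puiseux series in $\e$. By Lemma \ref{bounds}, it tends to $1/k$.

This series agrees with $\hat\tau$ for small real $\e>0$. After decreasing $\e_0$, it agrees with $\hat\tau$ on all of $\Omega$, by the identity theorem. Thus $\hat\tau(\e)\to1/k$ as $\e\to0$ in $\Omega$.

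Now choose $\omega\ne0$ with $D_0(\omega)\ne0$. The numbers $\e_j=\Theta/(2\pi ij-\log\omega)$, where $\pi$ has its usual meaning, tend to $0$ in $\Omega$ and satisfy $e^{-\Theta/\e_j}=\omega$. By Lemma \ref{complex}, $\hat\tau(\e_j)\to1/k-D_0(\omega)$. This is a contradiction.

If $\gamma$ is uniquely minimizing, the ball equals $\Acc_{SR}(T)$ near $\gamma(T)$. Since $dG_\tau\neq0$, the minimum points of $G_\tau$ lie on the sphere. So $\Sigma$ can also be defined from the sphere, and the same argument applies.
\end{proof}

\begin{rem}
The expansions of Section 2 require $\gamma$ to be strictly abnormal, and they do not cover the case where $T$ is exactly a conjugate time. Corollary \ref{corsub} says nothing about points where $\Delta^3=\Delta^2$ is not the whole tangent space.
\end{rem}

\end{document}
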